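\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Convergence of AAA rational approximation\\ on arbitrary sets and on domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convergence theorems are proved for the AAA algorithm, the standard method of rational approximation with free poles. The first concerns the classical algorithm, with arbitrary data on an arbitrary finite set, when each singular value decomposition commits a small Gaussian backward error. It reaches nearly the level of that error at a degree within a constant factor of the least possible one. Without the perturbation this is false. The second concerns piecewise analytic functions on curves, with corners and branch points allowed. If the minimal singular vector is replaced by a random blend of singular vectors, then with high probability the approximants have no poles on the curves, and at most degrees their errors are within a polynomial factor of the best possible. Best root-exponential rates are thus attained with the same constant in the exponent. As a consequence we obtain near-best rational solutions of Laplace problems on any polygon.
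\end{abstract}

\section{Introduction}

In 2018 Nakatsukasa, S\`ete, and Trefethen introduced a greedy procedure, the AAA algorithm, that has become the usual way to compute rational approximations \cite{aaa}. Such approximations are most valuable near singularities. Newman had shown that they converge to $|x|$ at the rate $\exp(-C\sqrt n\,)$ \cite{newman}, and Gopal and Trefethen turned this effect into a solver for Laplace problems on domains with corners \cite{gt}. Since optimizing the poles is a hard nonlinear problem, their ``lightning'' method prescribes them in advance. AAA prescribes nothing, yet in practice it finds the clustered poles and comes close to the best error. This has remained unexplained. The survey \cite[sec.~2]{acta} describes the theoretical challenge as follows: to show that AAA, or a modification of it, converges on the continuum that the samples represent, and that its approximations are near-best.

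Here we prove results of this kind. Let $Z\subset\C$ be a set of $M$ sample points, with data $f:Z\to\C$ scaled so that $|f|\le1$. At step $n$, AAA has support points $S_n=\{z_0,\dots,z_n\}\subset Z$ and weights $w\in\C^{S_n}$, which define a rational function of degree at most $n$,
\begin{equation}\label{bary}
r_n(z)=\frac{d_{fw}(z)}{d_w(z)},\qquad d_w(z)=\sum_y\frac{w_y}{z-y},
\end{equation}
where $(fw)_y=f(y)w_y$. Let $A_n$ be the Loewner matrix with entries
\[
L(x,y)=\frac{f(x)-f(y)}{x-y},\qquad x\in Z\setminus S_n,\quad y\in S_n .
\]
Then
\begin{equation}\label{err}
f(x)-r_n(x)=\frac{(A_nw)(x)}{d_w(x)},\qquad x\in Z\setminus S_n .
\end{equation}
The next support point $z_{n+1}$ is a sample at which $|f-r_n|$ is largest.

It remains to choose $w$. Fix $\tau\in(0,1]$ and numbers $\delta_y$ with $0<\delta_y\le\dist(y,Z\setminus\{y\})$, and let $\Delta$ be the diagonal matrix of the $\delta_y$, restricted to $S_n$ where appropriate. The entries of $A_n\Delta$ are at most $2$ in modulus. We study two rules.

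\medskip
\noindent\emph{Classical rule.} Take $w=\Delta v$, where $v$ is a minimal right singular vector of $A_n\Delta+\tau G_n$.

\smallskip
\noindent\emph{Blended rule.} Take $w=\Delta\sum_j g_jv_j\big/\sqrt{s_j^2+\tau^2}$, where $s_j$ and $v_j$ are the singular values and right singular vectors of $A_n\Delta$.

\medskip
\noindent The numbers $g_j$ and the entries of $G_n$ are independent standard complex Gaussians, drawn afresh at each step. If $Z$ and $f$ are real, $G_n$ may instead have standard real Gaussian entries. Almost surely no weight vanishes, so $r_n$ interpolates $f$ on $S_n$. With $\delta_y$ constant, the classical rule is the algorithm of \cite{aaa} with a random backward error in the SVD. The blended rule is a randomized relative of a modification due to Trefethen and Wilber \cite{tw}.

Section~2 contains three theorems. Theorem~\ref{thm1} shows that either rule converges for any data that can be approximated at all, at a degree comparable to the optimal one. Theorem~\ref{thm2} shows that the blended rule is near-best on curves, up to and including the singular points. Theorem~\ref{thm3} applies this to the Dirichlet problem. Section~3 summarizes the algorithm, Section~4 gives examples, and Section~5 lists variants. Earlier work and the limits of the results are discussed in the final section.

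\section{Near-best convergence theorems}

The idea is to compare AAA with Gram--Schmidt orthogonalization of the columns of a single matrix. The error at a point can be large only if the corresponding column is far from the span of those already chosen. The product of these distances is a volume, and the volume is bounded by singular values, which are small whenever good rational approximations exist.

We write $\|\cdot\|$ for the 2-norm, $\|\cdot\|_K$ for the supremum norm on a set $K$, and $\sigma_j(\cdot)$ for the $j$th largest singular value. The central quantity is
\begin{equation}\label{eta}
\eta_n(z)=\min\{\|w\|_n:\ d_w(z)=1\},\qquad \|w\|_n^2=\|A_nw\|^2+\tau^2\|\Delta^{-1}w\|^2,
\end{equation}
defined for $z\notin S_n$. Thus $1/\eta_n(z)$ is the norm of the functional $w\mapsto d_w(z)$. Padding $w$ with a zero shows that $\eta_{n+1}\le\eta_n$. For $x\in Z\setminus S_n$ we have
\begin{equation}\label{etalow}
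|d_w(x)|\le\sqrt M\,\|\Delta^{-1}w\|,\qquad\hbox{hence}\qquad \eta_n(x)\ge\tau/\sqrt M .
\end{equation}

Let $\kappa\ge1$. We call $Z$ \emph{$(J,\kappa)$-graded} if it can be partitioned into $J$ nonempty groups such that the group containing $y$ has diameter at most $\kappa\delta_y$, for every $y\in Z$. Any set is $(1,\kappa)$-graded with $\kappa=\diam Z/\min\delta_y$. Allowing $J>1$ keeps $\kappa$ moderate when the samples are exponentially clustered.

In the following lemma, $L$ is the $M\times M$ matrix with entries $L(x,y)$ off the diagonal. Its diagonal may be chosen freely.

\begin{lemma}\label{vol}
\underline{Volume inequality}. Let $Z$ be $(J,\kappa)$-graded, let $z_0,z_1,\dots$ be any sequence of distinct samples, and let $I$ be a set of $N$ consecutive step numbers. Then
\begin{equation}\label{volineq}
\prod_{n\in I}\min\{\eta_n(z_{n+1}),1\}\le\big(27\kappa^2\sqrt M\,\big)^N\prod_{j=1}^Nt_j,
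\end{equation}
where $t_j=\sigma_1(L\Delta)+4M$ for $j\le2J$ and $t_j=\sigma_{j-2J}(L\Delta)+\tau$ for $j>2J$.
\end{lemma}

\begin{proof}
In each group take a point $y_*$ with the least value of $\delta$, and call $a=y_*+\delta_{y_*}/2$ the anchor of the group. For every $x\in Z$ we have $|x-a|\ge\frac12\max\{\delta_x,\delta_{y_*}\}$. For $z$ in the group we have $|z-a|\le\frac32\kappa\delta_{y_*}$. Hence
\begin{equation}\label{anchor}
\frac{|z-a|}{|x-a|}\le3\kappa,\qquad\frac{|x-z|}{|x-a|}\le4\kappa,\qquad\frac{\delta_z}{|z-a|}\ge\frac2{3\kappa}.
\end{equation}
Define a matrix $T$ with $M$ columns by
\[
T\Delta^{-1}\hat w=\Big(L\hat w,\ \ \tau\Delta^{-1}\hat w,\ \ \big(d_{\hat w}(a),\,d_{f\hat w}(a)\big)_a\Big),\qquad\hat w\in\C^Z,
\]
where $a$ runs over the anchors. The last $2J$ rows of $T$ have entries at most $2$ in modulus, so $\sigma_j(T)\le t_j$. Let $b_n$ be the distance from column $z_{n+1}$ of $T$ to the span of columns $z_0,\dots,z_n$. The product $\prod_{n\in I}b_n$ is at most the volume spanned by the columns $z_{n+1}$, $n\in I$, and this is at most $\sigma_1(T)\cdots\sigma_N(T)$. It therefore suffices to prove
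\begin{equation}\label{key}
\min\{\eta_n(z_{n+1}),1\}\le27\kappa^2\sqrt M\,b_n .
\end{equation}

We may assume $b_n\le1/(3\kappa)$. Put $z=z_{n+1}$ and let $a$ be its anchor. There is a vector $\hat w$ supported on $S_n\cup\{z\}$ with $\hat w_z=\delta_z$ and $\|T\Delta^{-1}\hat w\|=b_n$. Set
\[
w_y=\hat w_y\,\frac{y-z}{y-a},
\]
which is supported on $S_n$. Then $d_w(z)=d_{\hat w}(a)-\delta_z/(a-z)$, so $|d_w(z)|\ge1/(3\kappa)$ by (\ref{anchor}). Next, multiply the identity
\[
(x-a)\,\frac{y-z}{y-a}=(x-z)+(z-a)\,\frac{x-y}{a-y}
\]
by $L(x,y)\hat w_y$ and sum over $y$. Since $(x-y)L(x,y)=f(x)-f(y)$ holds on the diagonal too, we get
\[
(x-a)(Lw)(x)=(x-z)(L\hat w)(x)+(z-a)\big(f(x)\,d_{\hat w}(a)-d_{f\hat w}(a)\big),\qquad x\in Z.
\]
Together with (\ref{anchor}) and $|w_y|\le4\kappa|\hat w_y|$, this gives
$\|w\|_n\le4\kappa b_n+3\kappa\sqrt{2M}\,b_n\le9\kappa\sqrt M\,b_n$. Dividing $w$ by $d_w(z)$ proves (\ref{key}).
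\end{proof}

The lemma says that good weights exist. The danger is that the minimal singular vector ignores them and makes $d_w$ nearly vanish at a sample. The next lemma shows that noise prevents this, with no assumption of a gap between singular values.

\begin{lemma}\label{noise}
\underline{Minimal singular vector of a perturbed matrix}. Let $X=X_0+G$ have at most $M$ rows and no more columns than rows, where $G$ is a standard complex Gaussian matrix. Let $c$ be a row vector and $v_0$ a unit vector with $\|X_0v_0\|\le\Lambda$, where $\Lambda\ge1$. For $0<\gamma<1$, with probability at least $1-\gamma$, a minimal unit right singular vector $v$ of $X$ satisfies
\[
\|X_0v\|\le(2M/\gamma)^C\Lambda,\qquad|cv|\ge(2M/\gamma)^{-C}\Lambda^{-3}|cv_0|,
\]
where $C$ is absolute. The same holds for real Gaussian $G$ if $X_0$ and $v_0$ are real.
\end{lemma}

\begin{proof}
By rotation invariance we may take $v_0$ to be the first coordinate vector. Write $X=[\,x\ \ X'\,]$ and $x_0=X_0v_0$. We may assume that $cv_0\ne0$ and that $X'$ has at least one column. Let $s_i$ be the singular values of $X'$. Split $x=x_\parallel+x_\perp$ into components in and orthogonal to the range of $X'$, and let $x_i$, $i\geq1$, be the coordinates of $x_\parallel$ in the left singular vectors. Almost surely $s_i$, $x_i$, and $x_\perp$ are nonzero.

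Put $Q=6M^2/\gamma$. With probability at least $1-\gamma/2$,
\begin{equation}\label{good}
\|G\|\le Q,\qquad s_i\ge1/Q,\qquad|x_i|\ge1/Q\quad\hbox{for all }i.
\end{equation}
The first bound is Markov's inequality. The others hold because a Gaussian of unit variance and any mean has modulus below $t$ with probability at most $t$. For $s_i$, apply this to the distance of each column of $X'$ from the span of the others; the least of these distances is at most $\sqrt M\min s_i$. Under (\ref{good}) we have $\|x\|\le2\Lambda Q$, so $\|X_0v\|\le\|Xv\|+Q\le\|x\|+Q\le3\Lambda Q$.

In the basis formed by $v_0$ and the right singular vectors of $X'$, the matrix $X^*X$ is an arrowhead matrix. Its least eigenvalue $\lambda$ is the unique root in $(0,\min s_i^2)$ of
\begin{equation}\label{secular}
\|x\|^2-\lambda=\sum_i\frac{s_i^2|x_i|^2}{s_i^2-\lambda},\qquad\hbox{that is,}\qquad R:=\|x_\perp\|^2=\lambda\Big(1+\sum_i\frac{|x_i|^2}{s_i^2-\lambda}\Big),
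\end{equation}
and $v$ is proportional to $(1,y)$ with $y_i=-s_ix_i/(s_i^2-\lambda)$. Each term of the first sum is at most $\|x\|^2$. Hence $|y_i|\le\|x\|^2/(s_i|x_i|)$, and under (\ref{good}),
\begin{equation}\label{ynorm}
\|(1,y)\|\le4\sqrt M\Lambda^2Q^4 .
\end{equation}

It remains to bound the value of $c$ on $(1,y)$ from below. Condition on $X'$, and use as coordinates for $x$ the directions of $x_\parallel$ and $x_\perp$, the number $\lambda$, and $s=\log\|x_\parallel\|$. Condition on all of these except $s$. The value in question is then $cv_0+e^sb$ with $b$ fixed. For $\epsilon\le\frac12$, the set of $s$ where its modulus is below $\epsilon|cv_0|$ lies in an interval of length $3\epsilon$. The conditional density of $s\in\mathbb R$ is proportional to
\[
\psi(s)=\exp(-\beta\|x-x_0\|^2)\;e^{js}\,R^{k/2-1}\,\frac{\partial R}{\partial\lambda},
\]
where $\beta$ is $1$ or $\frac12$, and $j,k$ are the real dimensions of the spaces in which $x_\parallel,x_\perp$ lie. By (\ref{secular}), both $R$ and $\partial R/\partial\lambda$ are positive combinations of $1$ and $e^{2s}$. So $\|x\|$ increases with $s$, $\|dx/ds\|\le\|x\|$, and
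\[
|\psi'/\psi|\le2\|x-x_0\|\,\|x\|+2M+4 .
\]
Suppose $\|x-x_0\|\le Q$ at some value of $s$. On the interval of length $1/(9\Lambda Q^2)$ to its left, $x$ moves by at most $1$, and $|\psi'/\psi|\le9\Lambda Q^2$. The normalized density at such an $s$ is therefore at most $9e\Lambda Q^2\le25\Lambda Q^2$. Thus the probability that (\ref{good}) holds and $|cv_0+e^sb|<\epsilon|cv_0|$ is at most $75\epsilon\Lambda Q^2$. Take $\epsilon=\gamma/(150\Lambda Q^2)$ and divide by (\ref{ynorm}).
\end{proof}

The blended rule is simpler. The map $g\mapsto w$ is an isometry from the 2-norm to $\|\cdot\|_n$. Hence, given $S_n$, for any linear functional $\phi$,
\begin{equation}\label{gauss}
\|w\|_n=\|g\|,\qquad\phi(w)=\Big(\sup_{w'\ne0}\frac{|\phi(w')|}{\|w'\|_n}\Big)\times(\hbox{a standard complex Gaussian}).
\end{equation}

Our first theorem assumes no smoothness of the data and no structure of the set.

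\begin{theorem}\label{thm1}
Let $Z$ be $(J,\kappa)$-graded, let $|f|\le1$, and suppose that some rational function $r$ of degree at most $m$ satisfies $\|f-r\|_Z\le\tau$. Let $1\le N\le M/2$, $\theta=(2m+2J)/N$, and $0<\gamma<1$. Then AAA with either rule, started from any $z_0$, satisfies
\begin{equation}\label{main1}
\min_{0\le n<N}\|f-r_n\|_Z\le(\kappa M/\gamma)^C\,\tau^{1-4\theta}
\end{equation}
with probability at least $1-\gamma$, where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Since $\|f-r_0\|_Z\le2$, we may assume $\theta<\frac14$ and $216\kappa^2M^{3/2}\tau^{1-\theta}<1$.

Let $L_r$ be the Loewner matrix of $r=p/q$ on $Z\times Z$, with diagonal $r'(y)$. It has rank at most $m$, because $q(x)q(y)L_r(x,y)$ is a polynomial of degree below $m$ in $x$. The off-diagonal entries of $L_r\Delta$ are at most $4$ in modulus. At most $m$ of its diagonal entries can exceed $4m$ in modulus, since otherwise it would have a strictly diagonally dominant submatrix of order $m+1$. Set $L(y,y)=0$ at these points and $L(y,y)=r'(y)$ at the others. Then $L\Delta$ is a matrix of rank at most $2m$ plus a matrix with entries bounded by $2\tau$. So $\sigma_{2m+1}(L\Delta)\le2M\tau$, and also $\sigma_1(L\Delta)\le2M+4m\le4M$. By Lemma~\ref{vol}, whatever support points are chosen, there is an $n<N$ with
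\begin{equation}\label{small}
\eta_n(z_{n+1})\le216\kappa^2M^{3/2}\tau^{1-\theta}.
\end{equation}

We claim that with probability at least $1-\gamma$,
\begin{equation}\label{quartic}
|f(x)-r_n(x)|\le(M/\gamma)^C\,\tau\,(\eta_n(x)/\tau)^4\qquad\hbox{for all } n<N,\ x\in Z\setminus S_n .
\end{equation}
It suffices to prove this for each $n$ and $x$, conditionally on the earlier steps, with failure probability $\gamma/M^2$. For the blended rule, (\ref{err}) and (\ref{gauss}) bound the error by $(M/\gamma)^C\eta_n(x)$, and (\ref{etalow}) then gives (\ref{quartic}).

For the classical rule, let $w^x$ attain the minimum $\eta=\eta_n(x)$. It is real if $Z$ and $f$ are real. Put $\nu=\|\Delta^{-1}w^x\|$, so that $M^{-1/2}\le\nu\le\eta/\tau$. Apply Lemma~\ref{noise} with
\[
X_0=A_n\Delta/\tau,\qquad v_0=\Delta^{-1}w^x/\nu,\qquad c_y=\delta_y/(x-y),\qquad\Lambda=\eta/(\tau\nu).
\]
Then $cv_0=1/\nu$, and by (\ref{err}) the error at $x$ is at most
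\[
\tau\|X_0v\|/|cv|\le(M/\gamma)^C\tau\Lambda^4\nu\le(M/\gamma)^CM^{3/2}\tau(\eta/\tau)^4 .
\]
This proves (\ref{quartic}). The maximal error at step $n$ occurs at $z_{n+1}$, so (\ref{small}) and (\ref{quartic}) give (\ref{main1}).
\end{proof}

Theorem~\ref{thm1} loses a constant factor in the degree and says nothing between the samples. We now remove both defects for the blended rule.

Let $K$ be a finite union of compact regular $C^2$ arcs and let $W\subset K$ be a finite set, possibly empty, with the convention $\dist(z,\emptyset)=1$. Write $D(z,t)$ for the open disk of radius $t$ about $z$. A continuous nonconstant function $f$ on $K$ with $|f|\le1$ is \emph{piecewise analytic} if there are $\alpha,c_1,C_1>0$ such that
\begin{itemize}
\item[(i)] $|f(z)-f(\omega)|\le C_1|z-\omega|^\alpha$ for $z\in K$ and $\omega\in W$;
\item[(ii)] for each $z\in K\setminus W$, the restriction of $f$ to $K\cap D(z,c_1\dist(z,W))$ extends to an analytic function on that disk, bounded by $C_1$.
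\end{itemize}
Fix $B\ge1$. Given the final degree $N$, choose $\tau$ with
\begin{equation}\label{taurange}
N^{-B\sqrt N}\le\tau\le N^{-1}\quad\hbox{if }W\ne\emptyset,\qquad N^{-BN}\le\tau\le N^{-1}\quad\hbox{if }W=\emptyset .
\end{equation}
Set
\[
k=\lceil\log_2(1/\tau)\rceil,\qquad\mu=(Nk)^{-2},\qquad\rho(z)=c_0\max\{\dist(z,W),\tau^{2/\alpha}\}.
\]
Here $c_0\le\min\{1,c_1/4\}$ is a constant so small that $\|\rho\|_K$ is at most the diameter of each arc. Note that $\rho$ is 1-Lipschitz. Take $\delta_y=\dist(y,Z\setminus\{y\})$, where $Z\subset K$ satisfies
\begin{equation}\label{net}
\dist(z,Z)\le\mu\rho(z)\quad(z\in K),\qquad\delta_y\ge\mu\rho(y)/2\quad(y\in Z).
\end{equation}
A maximal subset of $K$ with $|x-y|\ge\mu\min\{\rho(x),\rho(y)\}$ for $x\ne y$ will do. For the first two support points $z_0,z_1$ we take the samples nearest to two fixed points of $K\setminus W$ at which $f$ has different values.

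From now on $N$ is sufficiently large. Constants $C$ depend on $K$, $f$, $B$, and the fixed choices just made, and $a\lesssim b$ means $a\le N^Cb$. By (\ref{net}),
\[
\delta_y\le\rho(y)\lesssim\delta_y,\qquad M\le\frac C\mu\int_K\frac{|dz|}{\rho(z)}\le CN^2k^3\lesssim1 .
\]
Group the samples according to the nearest point of $W$ and the integer part of $\log_N\rho(y)$. This shows that $Z$ is $(J,\kappa)$-graded with $\kappa\lesssim1$, where $J\le C\sqrt N$ if $W\ne\emptyset$ and $J=1$ otherwise. In both cases
\begin{equation}\label{Jtau}
\tau^{-(2J+1)}\le N^{CN}.
\end{equation}

Put $\epsilon=N^{-1/2}k^{-2}$, and call $Y\subset Z$ \emph{dense} if $\dist(z,Y)\le\epsilon\rho(z)$ for all $z\in K$.

\begin{lemma}\label{repro}
\underline{Local reproduction}. If $S\subset Z$ has at most $N+1$ points, then $Z\setminus S$ contains two disjoint dense sets. If $Y$ is dense and $z\in K$, there are coefficients $\lambda_x=\lambda_x^{z,Y}$, indexed by $x\in Y\cap D(z,\rho(z)/8)$, such that $\sum|\lambda_x|\le2$ and $\sum\lambda_xp(x)=p(z)$ for all polynomials $p$ of degree at most $2k+1$.
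\end{lemma}

\begin{proof}
For $z\in K$, the disk $D(z,\epsilon\rho(z)/4)$ contains at least $\epsilon/(40\mu)\ge N+3$ samples, by (\ref{net}). Take a maximal disjoint family of these disks and two samples outside $S$ from each. This gives the two dense sets.

Let $I\subset K$ be an arc from $z$ that stays within distance $\rho(z)/16$ of $z$ and has diameter at least $\rho(z)/16$. Pommerenke's inequality \cite{pomm} implies that $\|p'\|_I\le6j^2\|p\|_I/\diam I$ for any continuum $I$ and any polynomial of degree at most $j$. Applying it to all derivatives and summing the Taylor series, we get
\[
|p(\zeta+t)-p(\zeta)|\le\big(e^{6j^2|t|/\diam I}-1\big)\|p\|_I,\qquad\zeta\in I .
\]
For $j=2k+1$ and $|t|\le2\epsilon\rho(z)$, the right side is at most $\frac12\|p\|_I$. Hence $|p(z)|\le\|p\|_I\le2\max|p(x)|$, the maximum being over $Y\cap D(z,\rho(z)/8)$. The Hahn--Banach theorem provides the coefficients.
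\end{proof}

\begin{lemma}\label{nopoles}
\underline{Absence of poles}. For the blended rule at a step $n\le N$, conditionally on $S_n$,
\[
\Ex\,\sup_{z\in K\setminus S_n}\big(\eta_n(z)\,|d_w(z)|\big)^{-1/2}\le CN .
\]
\end{lemma}

\begin{proof}
It suffices to treat one arc $z(t)$, $t\ge0$. The polynomial $q(z)=d_w(z)\prod_{y\in S_n}(z-y)$ has degree at most $n$ and can be written $q=\sum g_jq_j$, where the $q_j$ are a basis of the polynomials of that degree. Let $U(t)$ be the vector $(q_j(z(t)))_j$, normalized to unit length and multiplied by a phase $e^{i\varphi(t)}$ chosen so that $U'\perp U$. Put $\xi(t)=\sum g_jU_j(t)$. Then $|\xi|=\eta_n|d_w|$ away from $S_n$. For each $t$, $\xi(t)$ is a standard complex Gaussian, and $\xi'(t)$ is an independent one multiplied by $\|U'(t)\|$.

The variable $\im(\xi'/\xi)$ is symmetric, and its mean absolute value is $\|U'\|$. Subtracting the deterministic quantity $\varphi'$ cannot decrease this mean. Therefore
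\[
\int\|U'\|\,dt\le\Ex\int\Big|\frac d{dt}\arg q(z(t))\Big|\,dt\le Cn .
\]
The last step holds because, for any zero $\beta$ of $q$, the variation of $\arg(z(t)-\beta)$ is at most $\pi$ plus the total curvature of the arc. (Count intersections with lines through $\beta$ and apply Rolle's theorem.) Finally,
\[
\sup_t|\xi(t)|^{-1/2}\le|\xi(0)|^{-1/2}+\tfrac12\int|\xi'|\,|\xi|^{-3/2}\,dt .
\]
Take expectations, using independence and the fact that $\Ex|\xi|^{-3/2}$ is finite for a complex Gaussian.
\end{proof}

Let $E_n=\inf\|f-r\|_K$, the infimum being over rational functions of degree at most $n$. For a number $a$, write $a^+=\max\{a,\tau\}$.

\begin{theorem}\label{thm2}
Let $f$ be piecewise analytic on $K$, let $N$ be sufficiently large, and let $\tau$ and $Z$ satisfy \eqref{taurange} and \eqref{net}. Run AAA with the blended rule from $z_0,z_1$, on data bounded by $1$ that differ from $f$ by at most $\tau$. With probability at least $1-1/N$, none of $r_1,\dots,r_N$ has a pole on $K$, and
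\begin{equation}\label{main2}
\bigg(\prod_{n=1}^N\frac{\|f-r_n\|_K^+}{E_n^+}\bigg)^{1/N}\le N^C .
\end{equation}
In particular, for every $\theta\in(0,1)$, the bound $\|f-r_n\|_K\le N^{C/\theta}E_n^+$ holds for all but at most $\theta N$ of these degrees. Moreover,
\begin{equation}\label{main3}
\|f-r_n\|_K\le N^{CN/\ell}\,E_{n-\ell}^+\qquad\hbox{for all }1\le\ell\le n\le N .
\end{equation}
\end{theorem}

\begin{proof}
Redefine $f$ on $Z$ to equal the data. This changes the errors and the numbers $E_n$ by at most $\tau$, which is harmless. For each $z\in K$ there is then a polynomial $P_z$ of degree at most $k$ with
\[
|f-P_z|\le2\tau\quad\hbox{on }K\cap D(z,\rho(z)).
\]
Indeed, we use a Taylor polynomial from (ii) if $\dist(z,W)\ge\tau^{2/\alpha}$, and a constant from (i) otherwise.

\smallskip
\emph{Step 1. Smoothness of the Loewner matrix.} For $z\in K$ and $y\in Z$ there is a polynomial $p_{z,y}$ of degree at most $2k$ with
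\begin{equation}\label{local}
|f(x)-f(y)-(x-y)p_{z,y}(x)|\le4\tau,\qquad x\in K\cap D(z,\rho(z)/2).
\end{equation}
If $|y-z|<\rho(z)$, take $(P_z(x)-P_z(y))/(x-y)$. Otherwise take $P_z(x)-f(y)$ times the Taylor polynomial of degree $k$ of $1/(x-y)$ at $x=z$. If $x$ in (\ref{local}) is a sample other than $y$, then $|x-y|\ge\max\{\delta_x,\delta_y\}$, and so
\begin{equation}\label{star}
|L(x,y)-p_{z,y}(x)|\lesssim\tau/\max\{\rho(y),\rho(z)\}.
\end{equation}
Define the diagonal by $L(y,y)=\sum_x\lambda_x^{y,Z\setminus\{y\}}L(x,y)$. If $y\in D(z,\rho(z)/8)$, the points in this sum lie in $D(z,\rho(z)/2)$, so (\ref{star}) holds for $x=y$ too. Thus (\ref{star}) holds for all $y\in Z$ and $x\in Z\cap D(z,\rho(z)/8)$. Consequently, for any dense $Y$,
\begin{equation}\label{star2}
\Big|L(z,y)-\sum_x\lambda_x^{z,Y}L(x,y)\Big|\lesssim\tau/\max\{\rho(y),\rho(z)\},\qquad y,z\in Z.
\end{equation}

\smallskip
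\emph{Step 2. Singular values.} Let $Y,Y'$ be disjoint dense sets. Using (\ref{star2}) twice and the symmetry of $L$,
\[
\delta_y\Big|L(x,y)-\sum_{s\in Y,\ t\in Y'}\lambda_s^{x,Y}\lambda_t^{y,Y'}L(s,t)\Big|\lesssim\tau,\qquad x,y\in Z.
\]
Let $r$ have degree at most $j$ and error at most $2E_j^+$. Its Loewner matrix on $Y\times Y'$ has rank at most $j$ and satisfies $|L(s,t)-L_r(s,t)|\le4E_j^+/\delta_t$. In the sum above, $\delta_y\lesssim\delta_t$. Replacing $L(s,t)$ by $L_r(s,t)$ there gives
\begin{equation}\label{sv}
\sigma_{j+1}(L\Delta)\lesssim E_j^+,\qquad j\ge0 .
\end{equation}

\smallskip
\emph{Step 3. Between the samples.} Let
\[
H_n=\max_{x\in Z\setminus S_n}\eta_n(x).
\]
This sequence is nonincreasing, and $\tau\lesssim H_n$ by (\ref{etalow}). We claim that
\begin{equation}\label{offgrid}
\eta_n(z)\lesssim H_n,\qquad z\in K\setminus S_n .
\end{equation}
Take disjoint dense sets $Y,Y'\subset Z\setminus S_n$ and put $\lambda_x=\lambda_x^{z,Y}$. Let $w^x$ attain $\eta_n(x)$, put $R^x=A_nw^x$, and define
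\[
\tilde w_y=\sum_x\lambda_x\,w_y^x\,\frac{z-y}{x-y},\qquad y\in S_n .
\]
Then $d_{\tilde w}(z)=\sum\lambda_x=1$. Since $|z-x|\lesssim\delta_x$, we have $|z-y|\lesssim|x-y|$, so $\tau\|\Delta^{-1}\tilde w\|\lesssim H_n$. For $t\in Y'$, partial fractions and $d_{w^x}(x)=1$ give
\[
\sum_y\frac{w_y^x}{x-y}L(t,y)=L(x,t)+\frac{R^x(t)-R^x(x)}{x-t},
\]
and therefore
\[
(A_n\tilde w)(t)=\sum_x\lambda_x\Big(R^x(t)+\frac{z-x}{x-t}\big(R^x(t)-R^x(x)\big)\Big)+\sum_x\lambda_x(z-x)L(x,t).
\]
The first sum is $\lesssim H_n$ in modulus. The second is $\lesssim\tau$ by (\ref{star}), because the polynomial $(z-x)p_{z,t}(x)$ vanishes at $x=z$. By (\ref{star2}) with the dense set $Y'$, the bound $|A_n\tilde w|\lesssim H_n$ extends to all rows. This proves (\ref{offgrid}).

Now let $w$ be the weight vector chosen by the algorithm. Fix $z\in K\setminus S_n$, let $y_*$ be the nearest support point, and put $e_y=f(z)-f(y)-(z-y)p_{z,y}(z)$. Then $|e_y|\le4\tau$ and
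\[
\big(f(z)-r_n(z)-e_{y_*}\big)\,d_w(z)=\sum_yw_y\,p_{z,y}(z)+\sum_{y\ne y_*}w_y\,\frac{e_y-e_{y_*}}{z-y}.
\]
In the last sum $|z-y|\ge\delta_y/2$. By (\ref{star}), the first sum differs from $\sum_x\lambda_x(A_nw)(x)$ by $\lesssim\tau\|\Delta^{-1}w\|$. Hence
\begin{equation}\label{pointwise}
|f(z)-r_n(z)|\lesssim\tau+\|w\|_n/|d_w(z)| .
\end{equation}

\smallskip
\emph{Step 4. The greedy choice.} We have $\delta_{z_0},\delta_{z_1}\gtrsim1$ and $|f(z_0)-f(z_1)|\gtrsim1$. The coordinate vectors at $z_0$ and $z_1$ thus have $\|\cdot\|_n$-norm $\lesssim1$. Testing with them shows that $H_n\lesssim1$, and that each functional $w\mapsto(A_nw)(x)$ has norm $\gtrsim1$.

By (\ref{gauss}), Lemma~\ref{nopoles}, and a union bound, the following therefore hold with probability at least $1-1/N$, for all $1\le n\le N$:
\[
\|w\|_n\lesssim1,\qquad|(A_nw)(x)|\gtrsim1\quad(x\in Z\setminus S_n),\qquad|d_w(z)|\gtrsim1/\eta_n(z)\quad(z\in K\setminus S_n).
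\]
The last inequality excludes poles on $K$. Since also $|d_w(x)|\le\|w\|_n/\eta_n(x)$, equation (\ref{err}) shows that $\eta_n(x)\lesssim|f(x)-r_n(x)|\lesssim\eta_n(x)$ on $Z\setminus S_n$. The error is largest at $z_{n+1}$, so $H_n\lesssim\eta_n(z_{n+1})$. With (\ref{offgrid}) and (\ref{pointwise}) we obtain
\begin{equation}\label{chain}
E_n^+\le\|f-r_n\|_K^+\lesssim H_n\lesssim\min\{\eta_n(z_{n+1}),1\}.
\end{equation}

\smallskip
\emph{Step 5. Conclusion.} Combining (\ref{chain}), Lemma~\ref{vol}, (\ref{sv}), and then (\ref{Jtau}),
\begin{equation}\label{prodH}
\prod_{n=1}^NH_n\le N^{CN}\prod_{j=0}^{N-2J-1}E_j^+\le N^{CN}\tau^{-(2J+1)}\prod_{n=1}^NE_n^+\le N^{C'N}\prod_{n=1}^NE_n^+ .
\end{equation}
This proves (\ref{main2}). Every factor in (\ref{main2}) is at least $1$, which gives the statement about exceptional degrees. Finally, since $H_j\gtrsim E_j^+$ for every $j$, we may discard factors from (\ref{prodH}). By monotonicity,
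\[
H_n^\ell\le\prod_{j=n-\ell+1}^nH_j\le N^{CN}\prod_{j=n-\ell+1}^nE_j^+\le N^{CN}(E_{n-\ell}^+)^\ell,
\]
and (\ref{main3}) follows from (\ref{chain}).
\end{proof}

We turn to the problem of \cite{gt}. Let $\Omega$ be the interior of a simple polygon $\Gamma$, convex or not, with vertex set $W$. Let $h$ be a real nonconstant continuous function on $\Gamma$ that is analytic on each closed side. Let $u$ be the harmonic function in $\Omega$ with boundary values $h$, and let $f$ be analytic in $\Omega$ with $\re f=u$.

Since $h$ is Lipschitz and $\Omega$ satisfies an exterior cone condition, $u$ is H\"older continuous on $\overline\Omega$, with some exponent $\alpha<1$. Then $|f'|\le C\dist(\cdot,\Gamma)^{\alpha-1}$, so $f$ is H\"older continuous too. Schwarz reflection, applied to $f$ minus the analytic extension of $h$ from a side, gives (ii). After scaling, $f$ is thus piecewise analytic on $K=\Gamma$. The natural benchmark is now
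\[
\mathcal E_n=\inf\|u-\re r\|_\Omega,
\]
taken over all rational $r$ of degree at most $n$ with no poles in $\overline\Omega$. This includes every lightning approximation of that degree, however its poles are placed.

\begin{theorem}\label{thm3}
Apply the algorithm of Theorem~\ref{thm2} to this $f$ on $\Gamma$, and let $\tilde r_n$ be $r_n$ minus its principal parts at the poles in $\Omega$. With probability at least $1-1/N$, the conclusions of that theorem hold with $\|u-\re\tilde r_n\|_\Omega$ in place of $\|f-r_n\|_K$ and $\mathcal E_n$ in place of $E_n$.
\end{theorem}

\begin{proof}
Step 5 above can be repeated verbatim once we show that
\begin{equation}\label{two}
\|f-\tilde r_n\|_\Omega\lesssim\|f-r_n\|_\Gamma\qquad\hbox{and}\qquad\sigma_{j+1}(L\Delta)\lesssim\mathcal E_j^+ .
\end{equation}

The first is an estimate of Gonchar--Grigoryan type \cite{gg}, and we include a proof. Let $\varepsilon=\|f-r_n\|_\Gamma$. For each pole of $r_n$ in $\Omega$, counted with multiplicity, let $b_i$ map $\Omega$ conformally onto the unit disk and send that pole to $0$. Put $t=n/(n+1)$ and $V=\bigcup_i\{|b_i|<t\}$. The maximum principle for $(f-r_n)\prod b_i$ gives $|f-r_n|\le\varepsilon t^{-n}\le3\varepsilon$ on $\partial V$. On $\Gamma$, the sum of the principal parts is, up to sign, the Cauchy integral of $f-r_n$ over $\partial V$. Koebe's theorem gives $1/\dist(\zeta,\Gamma)\le4|b_i'(\zeta)|/(1-|b_i(\zeta)|^2)$. So on $\Gamma$ this sum is at most
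\[
\frac{3\varepsilon}{2\pi}\cdot n\cdot\frac{8\pi t}{1-t^2}\le6n(n+1)\,\varepsilon .
\]
The maximum principle for $f-\tilde r_n$ yields the first bound in (\ref{two}).

For the second, take $r$ of degree at most $j$ with $\|u-\re r\|_\Omega\le2\mathcal E_j^+$. Then $|(f-r)'|\le4\mathcal E_j^+/\dist(\cdot,\Gamma)$ in $\Omega$. Each $y\in Z$ can be joined to a fixed point $z_*\in\Omega$ by a path of bounded length on which the distance to $\Gamma$ is at least a constant times the arc length from $y$. Let $y'$ be the point of this path at arc length
\[
t_0=\min\{\tau^{2/\alpha},\ \tfrac14\tau\min_x\delta_x\}.
\]
Add a constant to $r$ so that $r(z_*)=f(z_*)$. Integration along the path gives $|f(y')-r(y')|\le C\mathcal E_j^+\log(1/t_0)\lesssim\mathcal E_j^+$, and H\"older continuity gives $|f(y')-f(y)|\le\tau$. For distinct samples $s,t$ we also have $|(s-t)^{-1}-(s'-t')^{-1}|\le\tau/\delta_t$. Hence
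\[
|L(s,t)-L_r(s',t')|\lesssim\mathcal E_j^+/\delta_t .
\]
The matrix $(L_r(s',t'))$ has rank at most $j$, and using it in Step 2 completes the proof.
\end{proof}

\section{The algorithm}

The procedure analyzed in Theorems~\ref{thm2} and~\ref{thm3} is as follows.

\begin{quote}\em
1. Choose $N$ and $\tau$, and sample $f$ on a set $Z$ clustered near the singular points.\\
2. Choose two support points away from the singularities, with different values of $f$.\\
3. For $n=1,\dots,N$:\\
\hspace*{1.5em}3a. Compute the SVD of $A_n\Delta$.\\
\hspace*{1.5em}3b. Form $w$ by the blended rule and $r_n$ by \eqref{bary}.\\
\hspace*{1.5em}3c. Add the sample of largest error to the support set.\\
4. For a Laplace problem, discard the principal parts inside $\Omega$ and take the real part.
\end{quote}

The loop costs $O(MN^3)$ operations, the same as ordinary AAA. The anchors and the reproducing coefficients occur only in the proofs. The grid depends on the positions of the singularities and on a lower bound for their H\"older exponents. Nothing about the poles is supplied.

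For a Laplace problem, step 1 requires values of $u$ and its harmonic conjugate to accuracy $\tau$. These may come from any linear solver, such as the lightning method with a generous number of poles. Theorem~\ref{thm3} does not analyze that solver. It shows that the remaining, nonlinear problem of finding a near-best rational solution is solved in a polynomial number of operations.

\section{Examples}

\emph{Newman's function.} Let $f(x)=|x|$, $K=[-1,1]$, $W=\{0\}$, and $\tau=N^{-\sqrt N}$. Stahl proved that the error of best real approximation is asymptotic to $8e^{-\pi\sqrt n}$ \cite{stahl}. Taking $\ell\approx N^{3/4}\sqrt{\log N}$ in (\ref{main3}), we find that with probability at least $1-1/N$,
\[
\|f-r_N\|_{[-1,1]}\le\exp\!\big(-\pi\sqrt N+O(N^{1/4}\sqrt{\log N}\,)\big).
\]
In the same way, for any piecewise analytic $f$, a bound $E_n\le\exp(-(c+o(1))\sqrt n\,)$ is inherited by $r_N$ with the same $c$. The same is true of $\mathcal E_n$ and $\re\tilde r_N$ on any polygon. The value of $c$ need not be known.

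\smallskip
\emph{Analytic functions.} Let $W=\emptyset$ and $\tau=N^{-N}$, and suppose $E_n^{1/n}\to q\in(0,1)$. Taking $\ell\approx\sqrt{N\log N}$ shows that $\|f-r_N\|_K^{1/N}\to q$ in probability. This applies also to disconnected $K$, as in Zolotarev's sign problem.

\smallskip
\emph{The classical rule at a singularity.} Sample $|x|$ at the points $\pm e^{-j/k^2}$, $0\le j<k^3$, where $k=\lceil\log_2(1/\tau)\rceil$, and let $\delta_y$ be the distance to the nearest other sample. This set is $(2k,O(k^2))$-graded, and $m=O(k^2)$ by Newman's theorem. Apply Theorem~\ref{thm1} with $\theta=\frac18$ and $\gamma=1/k$. For small $\tau$, the classical rule reaches error $k^C\sqrt\tau$ on the samples at degree $O(k^2)$, which is root-exponential convergence.

\smallskip
\emph{Failure without noise.} Let $Z$ consist of $M/2$ equispaced points in each of $[-2,-1]$ and $[1,2]$, and let $f=\operatorname{sign}x$. Then $m=O(\log(1/\tau))$, independently of $M$. But $A_n^*A_n$ is block diagonal, with one block for each interval. If $G_n=0$, there is therefore a minimal singular vector supported in one interval, and it gives $r_n\equiv\pm1$. The error can remain equal to $2$ for all $n<M/2-1$. So Theorem~\ref{thm1} fails for the unperturbed algorithm. This stagnation on sign functions was observed and diagnosed in \cite{tw}.

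\section{Variants}

\emph{Inexact maximization.} The point $z_{n+1}$ need only carry a fraction $M^{-b}$ of the maximal error, for a fixed $b$. The proofs are unchanged, with constants depending on $b$.

\smallskip
\emph{Higher accuracy.} Taking $N\approx(2m+2J)\log(1/\tau)$ in Theorem~\ref{thm1}, when $M$ permits, replaces $\tau^{1-4\theta}$ by a constant times $\tau$.

\smallskip
\emph{Curved domains.} The first estimate in (\ref{two}) holds on any Jordan domain. Suppose $f$ is analytic in such a domain, continuous on its closure, and piecewise analytic on its piecewise $C^2$ boundary. Then the functions $\tilde r_n$ satisfy (\ref{main2}) and (\ref{main3}) throughout the domain.

\section{Discussion}

For prescribed poles, root-exponential convergence was established in \cite{gt}, and sharp rates for tuned clustering are studied in \cite{hht,xiang}. Those results construct approximations from knowledge of the singularities. Ours compare a computed approximation directly with the best one. AAA has been used to compress linear solutions in \cite{conf} and to select poles for Laplace problems in \cite{ct}. The general guarantee recorded for it in \cite{acta} is that it terminates at the latest when all the data are interpolated. Denisov and Yattselev \cite{dy} study AAA approximants on an interval for Nevanlinna--Pick functions and P\'olya frequency series. We know of no published convergence theorem for AAA that covers general sets or general corner singularities.

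The idea of blending singular vectors is due to Trefethen and Wilber \cite{tw}. They use deterministic weights $1/s_j^2$, having found that $1/s_j$ gave somewhat larger errors in experiments. Mitchell \cite{mitchell} uses a complex combination of the last two singular vectors to avoid real poles. Our theorems do not cover those deterministic rules. Gilles and Wilber \cite{gw} select support points by pivoted factorization of a Loewner matrix. Lemma~\ref{vol} shows that a pivoting principle is already implicit in AAA.

Several tools are borrowed. The connection between rational degree and Loewner rank is classical \cite{aa}. Bounding a product of greedy errors by a determinant is the method of DeVore, Petrova, and Wojtaszczyk for reduced bases \cite{dpw}. The noise model and the bound on $s_i$ in (\ref{good}) belong to smoothed analysis \cite{sst}. The length estimate in Lemma~\ref{nopoles} is in the spirit of Spijker's lemma, as treated in \cite{wt}.

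The results have limits. The exponents $C$ and the sampling density have not been optimized, so the bounds determine rates of convergence and are not useful numerical estimates at small degrees. Independent Gaussian backward errors are a model of rounding, and we have not carried out a floating point analysis. For the classical rule we control the error only on the samples, and the degree only up to a constant factor. We do not know whether a single random perturbation of the data, followed by exact arithmetic, would suffice in Theorem~\ref{thm1}. Nor do we know whether the exceptional degrees in Theorem~\ref{thm2} really occur.

\end{document}
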